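\documentclass[envcountsame]{llncs}

\usepackage{times,amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Div}{\mathrm{Div}}

\begin{document}

\title{Prime Divisors and Equations in Metabelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We prove that no algorithm decides whether a finite system of equations has a
solution in the metabelian group $\BS(1,2)=\langle a,t\mid tat^{-1}=a^2\rangle$.
Thus there is a one-relator group with undecidable Diophantine problem. The
problem is decidable for the Baumslag--Solitar group $\BS(m,n)$ if and only if
$|m|=|n|$. It is undecidable for every finitely generated torsion-free
abelian-by-cyclic group that is not polycyclic. The proof uses equations to
restrict the prime divisors of numbers such as $2^k-1$. We also obtain
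undecidability for two-dimensional lamplighter groups, and we show that
equations with rational constraints are decidable in a finitely generated
metabelian group exactly when the group is virtually abelian.
\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group. An \emph{equation} over $G$ is an
expression $w=w'$, where $w$ and $w'$ are words in the generators, some
variables, and their inverses. The \emph{Diophantine problem} for $G$ asks
whether a given finite system of equations has a solution in $G$. The word
problem and the conjugacy problem are special cases. In the Diophantine
problem \emph{with rational constraints} one may also require variables to lie
in given rational subsets of $G$, that is, in images of regular languages.
This version contains the generalized word problem as well as the submonoid
and rational subset membership problems.

The Diophantine problem is decidable for free groups~\cite{Mak82}, even with
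rational constraints~\cite{DGH05}. It is also decidable for hyperbolic
groups~\cite{DG10}, and hence for one-relator groups with torsion. Whether it
is decidable for all one-relator groups has, to our knowledge, remained open.
See~\cite{NB22} for positive results, and the recent paper of Gray and
Levine~\cite{GL26} for undecidability in larger classes.

Finitely generated metabelian groups have a decidable generalized word
problem~\cite{Rom74}. Lohrey and Steinberg~\cite{LS11} showed that this does
not extend to submonoids. They passed from the group to a problem about
modules and encoded tilings in it, obtaining undecidability for the free
metabelian group of rank $2$ and for $\Z\wr(\Z\times\Z)$. They also proved
that rational subset membership is undecidable for two-dimensional lamplighter
groups. Submonoid membership was later shown to be undecidable already for
$\Z\wr\Z$~\cite{LSZ15}. For equations, undecidability is known in free
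metabelian groups~\cite{Rom79}, in non-abelian free nilpotent
groups~\cite{DLS15} and, by a theorem of Dong~\cite{Dong25}, in $\Z\wr\Z$.
Further solvable groups are studied in~\cite{GMO20}.

These methods do not reach the metabelian groups $\BS(1,n)$, where
\[\BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle\qquad(m,n\neq0).\]
Neither $\Z\wr\Z$ nor the Heisenberg group is a section of $\BS(1,n)$, and
even rational subset membership is decidable in $\BS(1,n)$ for
$n\geq2$~\cite{CCZ20}. Kharlampovich, L\'opez and Myasnikov~\cite{KLM20}
published a proof that the Diophantine problem for $\BS(1,n)$ is decidable.
They later reported a gap in it, and the revised version of their paper proves
decidability for quadratic equations. The question for equations with rational
constraints is raised in~\cite{GL26}.

Our main result is that the Diophantine problem for $\BS(m,n)$ is undecidable
whenever $|m|\neq|n|$, even for a fixed system in which a single constant
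varies. In particular, the question about one-relator groups has a negative
answer, and $\BS(1,2)$ is a counterexample. We then extend the result to all
finitely generated torsion-free abelian-by-cyclic groups that are not
polycyclic.

As in~\cite{Dong25,KLM20}, we view equations as linear conditions on the
abelian normal subgroup whose coefficients involve unknown exponents. For
$\BS(1,2)$ this gives addition and divisibility of exponents. These alone have
a decidable existential theory~\cite{Bel76,Lip78}. The new step is that
equations can also assert that a polynomial has a root modulo $2^k-1$, and
that this restricts the prime divisors of $k$. The model is a problem from the
shortlist of the 1998 International Mathematical Olympiad~\cite{IMO}: the
number $2^k-1$ divides some $x^2+9$ if and only if $k$ is a power of $2$. From
a relative version of this fact we define multiplication. This last step
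follows the pattern of Denef~\cite{Den79}, who defined multiplication from
addition, divisibility and the relation ``$c=\pm\ell^sb$ for some $s$'', with
$\ell$ a fixed prime.

In the last section we prove undecidability for the two-dimensional
lamplighter groups of~\cite{LS11}. We also show that, with rational
constraints, the problem is undecidable for every finitely generated
metabelian group that is not virtually abelian. Without constraints we do not
obtain such a classification. In particular, we do not settle the Diophantine
problem for $\Z/n\Z\wr\Z$ or for the polycyclic groups $\Z^2\rtimes\Z$ of
exponential growth.

\section{The exponential divisibility problem}\label{sec:div}

Fix a rational number $\lambda\notin\{0,1,-1\}$, write $\lambda=u/v$ in lowest
terms, and put $R=\Z[\lambda,\lambda^{-1}]=\Z[1/uv]$. A \emph{term} is an
expression $L=c_0+c_1x_1+\cdots+c_kx_k$ with integer coefficients and integer
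variables. An \emph{exponential polynomial} is a finite sum
$\sum_jd_j\lambda^{L_j}$, where the $d_j$ are integers and the $L_j$ are
terms. A \emph{modulus} is an exponential polynomial obtained by multiplying
out a product $(\lambda^{L_1}-1)\cdots(\lambda^{L_r}-1)$.

A \emph{$\lambda$-system} is a finite set of conditions of the forms
\[L=0\qquad\text{and}\qquad f\mid g,\]
where $L$ is a term, $f$ is a modulus and $g$ is an exponential polynomial.
The condition $f\mid g$ holds at $x\in\Z^k$ if $g(x)\in f(x)R$. The
\emph{exponential divisibility problem} for $\lambda$ is as follows.

\medskip

\noindent
INPUT: A $\lambda$-system.

\medskip

\noindent
QUESTION: Does it have a solution in integers?

\medskip

We need a slightly finer notion than solvability. A solution is \emph{proper}
if the left-hand side of every condition $f\mid g$ is non-zero at it. A set
$W\subseteq\Z^d$ is \emph{definable} if there is a $\lambda$-system such that
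the first $d$ coordinates of every solution form an element of $W$, and every
element of $W$ extends to a proper solution.

Let $\Gamma_\lambda=R\rtimes\Z$, where $1\in\Z$ acts by multiplication with
$\lambda$. Suppose that $n/m=\lambda$, so that $m=ev$ and $n=eu$ for a
non-zero integer $e$. There is a homomorphism
\[\varphi\colon\BS(m,n)\to\Gamma_\lambda,\qquad a\mapsto(1,0),\quad t\mapsto(0,1),\]
which is an isomorphism when $m=1$. We use the letters $a,t$ also for the
images of these generators in other groups.

\begin{lemma}\label{translation}
From a $\lambda$-system $S$ in the variables $x_1,\ldots,x_k$ one can compute
a system $E$ of equations with constants $a,t$, whose variables include
$T_1,\ldots,T_k$, such that the following hold.
\begin{enumerate}[(1)]
\item Every solution of $E$ in $\Gamma_\lambda$ has $T_i=t^{x_i}$ for all $i$,
where $x$ is a solution of $S$.
\item If $x$ is a proper solution of $S$, then $E$ has a solution in
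$\BS(m,n)$ with $T_i=t^{x_i}$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a term $L=c_0+\sum_ic_ix_i$ let $T_L$ be the word
$t^{c_0}T_1^{c_1}\cdots T_k^{c_k}$. For an exponential polynomial
$g=\sum_jd_j\lambda^{L_j}$ and a variable $Y$ put
\[g*Y=\prod_jT_{L_j}Y^{ed_j}T_{L_j}^{-1}.\]
The system $E$ contains the equations $T_it=tT_i$, and the equation $T_L=1$
for each condition $L=0$ of $S$. For each condition $f\mid g$ it has three new
variables $X,Y,Z$, equations saying that they commute with $a$, and the
equations
\begin{equation}\label{gadget}
Z^e=a^e(f*X),\qquad g*Z=f*Y.
\end{equation}

(1) In $\Gamma_\lambda$ the centralizer of $t$ is $\langle t\rangle$ and the
centralizer of $a$ is $R$. So a solution has $T_i=t^{x_i}$, and $x$ satisfies
the linear conditions of $S$. The variables $X,Y,Z$ take values
$\xi,\eta,\zeta\in R$. After cancelling $e$, the equations \eqref{gadget} say
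that
\begin{equation}\label{gadget2}
\zeta=1+f(x)\xi,\qquad g(x)\zeta=f(x)\eta.
\end{equation}
Hence $g(x)=f(x)(\eta-g(x)\xi)\in f(x)R$.

(2) Applying the defining relation $|j|$ times shows that, in $\BS(m,n)$,
\begin{equation}\label{conj}
t^ja^{e\eta}t^{-j}=a^{e\lambda^j\eta}
\quad\text{whenever $\eta$ and $\lambda^j\eta$ are integers.}
\end{equation}
Put $T_i=t^{x_i}$ and consider a condition $f\mid g$. We have
$f(x)=\prod_i(\lambda^{k_i}-1)$ with all $k_i\neq0$. Let $D$ be the product of
the denominators of the numbers $\lambda^{k_i}$. Then
$Df(x)=\pm\prod_i(u^{|k_i|}-v^{|k_i|})$ is an integer coprime to $uv$. For
large $N$, choose an integer $\zeta$ that is congruent to $1$ modulo $Df(x)$
and to $0$ modulo $(uv)^N$. Put $\xi=(\zeta-1)/f(x)$ and
$\eta=\zeta g(x)/f(x)$, so that \eqref{gadget2} holds.

Since $\xi\in D\Z$, the product of $\xi$ with any power of $\lambda$ occurring
in the expansion of $f(x)$ is an integer. Since $g(x)/f(x)\in R$, both $\eta$
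and $\zeta$ are integers divisible by a high power of $uv$. So for $X=a^\xi$,
$Y=a^\eta$, $Z=a^\zeta$ every conjugate in \eqref{gadget} can be evaluated by
\eqref{conj}. The equations \eqref{gadget} then follow from \eqref{gadget2}.
\qed
\end{proof}

\begin{proposition}\label{between}
Suppose that $\varphi$ factors as $\BS(m,n)\to G\to\Gamma_\lambda$, and let
$W\subseteq\Z$ be definable. Then there is a system $E$ of equations over $G$
such that, for every $k\in\Z$, the system $E$ has a solution with $T_1=t^k$ if
and only if $k\in W$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{translation} to a system defining $W$. If $k\in W$, then $E$
has a solution in $\BS(m,n)$ with $T_1=t^k$, and we map it to $G$. Conversely,
such a solution in $G$ maps to one in $\Gamma_\lambda$, and so $k\in W$.
\qed
\end{proof}

The following theorem is the heart of the paper. It is proved in the next
section.

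\begin{theorem}\label{main}
For every rational $\lambda\notin\{0,1,-1\}$, every recursively enumerable
subset of $\Z^d$ is definable. In particular, the exponential divisibility
problem for $\lambda$ is undecidable.
\end{theorem}

Taking for $W$ a recursively enumerable set that is not recursive, we obtain
the result for groups.

\begin{corollary}\label{undec}
Let $|m|\neq|n|$ and $\lambda=n/m$. The Diophantine problem is undecidable for
$\BS(m,n)$, for the metabelian group $\Gamma_\lambda$, and for every finitely
generated group through which $\varphi$ factors. In each case this holds for a
fixed system in which one constant varies. In particular, the one-relator
group $\BS(1,2)$ has an undecidable Diophantine problem.
\end{corollary}

This completes the picture for Baumslag--Solitar groups.

\begin{theorem}\label{classification}
The Diophantine problem for $\BS(m,n)$ is decidable if and only if $|m|=|n|$.
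\end{theorem}

\begin{proof}
If $|m|=|n|$, then $\BS(m,n)$ is well known to have a finite index subgroup
$F\times\Z$ with $F$ free of finite rank. Ciobanu, Holt and Rees~\cite{CHR20}
proved that the Diophantine problem is decidable for every group that is
virtually a direct product of finitely many hyperbolic groups. The remaining
cases are covered by Corollary~\ref{undec}.
\qed
\end{proof}

\section{Defining multiplication}\label{sec:mult}

We call a relation on $\Z$ \emph{expressible} from some given relations if it
is obtained from them and from linear equations by substitution of terms,
conjunction and existential quantification. A relation expressible from
definable relations is definable: rename auxiliary variables and take the
union of the systems. Put
\[\Div=\{(b,c)\in\Z^2\mid b\neq0,\ c\in b\Z\}.\]
Note that $\Div(b,0)$ expresses $b\neq0$.

Let $\ell$ be a prime and let $M\geq1$ be coprime to $\ell$. A binary relation
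$\rho$ on the non-zero integers is an \emph{$(\ell,M)$-test} if it has the
following two properties.
\begin{enumerate}[(T1)]
\item $\rho(b,\ell^sb)$ holds for all $b\neq0$ and $s\geq0$.
\item If $\rho(b,c)$ holds and $c$ is congruent to $1$ or $2$ modulo $M$, then
every prime divisor of $c$ divides $\ell Mb$.
\end{enumerate}
For Theorem~\ref{main} only the case $M=1$ is needed.

\begin{lemma}\label{mult}
The relation $z=xy$ is expressible from $\Div$ and any $(\ell,M)$-test $\rho$.
\end{lemma}

\begin{proof}
In this proof $b\mid c$ stands for $\Div(b,c)$. Let $P$ be the set of all
powers $q>1$ of $\ell$ that are congruent to $1$ modulo $M(\ell^3-1)$. This
set is closed under squaring, and its elements are at least $8$.

\medskip

\noindent
{\em Claim 1.} The set $P$ is expressible.

\medskip

\noindent
We use the conditions $q\neq1$, $M(\ell^3-1)\mid q-1$ and $\rho(1,q)$. They
hold on $P$ by (T1). Conversely, they imply that $q$ is coprime to $M$, so
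$q=\pm\ell^s$ by (T2). If $q=-\ell^s$, then $\ell^3-1$ divides one of $2$,
$\ell+1$, $\ell^2+1$. This is impossible, since these numbers are smaller than
$\ell^3-1$.

\medskip

\noindent
{\em Claim 2.} The relation ``$q\in P$ and $q'=q^2$'' is expressible.

\medskip

\noindent
We use the conditions
\[q,q'\in P,\qquad q'\neq q,\qquad q-1\mid q'-1,\qquad\rho(q+1,q'+q).\]
They hold for $q'=q^2$ by (T1). Conversely, the first three imply
$q'=q^{k+1}$ for some $k\geq1$. Then $q'+q=q(q^k+1)$, and this number is
congruent to $2$ modulo $M$. By (T2), all its prime divisors divide
$\ell M(q+1)$, and hence divide $q(q^2-1)$.

Zsigmondy's theorem~\cite{Zsi92} says that for integers $q\geq3$ and $j\geq3$
there is a prime modulo which $q$ has multiplicative order exactly $j$. If
$k\geq2$, then such a prime for $j=2k$ divides $q^k+1$ but not $q(q^2-1)$.
Therefore $k=1$.

\medskip

From now on we may use $q^2$ in terms whenever $q\in P$. For $q\in P$, call an
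integer $x$ \emph{$q$-small} if $\ell^2x+1\mid q-1$. In that case
$|x|\leq q/4$, and $x$ is also $q^2$-small. Since $\ell^2x+1$ is coprime to
$\ell$, any finitely many integers are $q$-small for a common $q\in P$.

\medskip

\noindent
{\em Claim 3.} The relation ``$q\in P$, $x$ is $q$-small and $y=qx$'' is
expressible.

\medskip

\noindent
Let $q\in P$ and let $x$ be $q$-small. We use the conditions
\[q-1\mid y-x,\qquad\ell^2(y-x)+q-1\mid q^2-2q+1,\qquad q\mid y.\]
The first says that $y-x=(q-1)x'$ for an integer $x'$. Given this, the second
says that $x'$ is $q$-small, and the third says that $x\equiv x'\pmod q$. Two
$q$-small integers differ by at most $q/2$. So the conditions hold if and only
if $x'=x$, that is, $y=qx$.

\medskip

Finally, we claim that $z=xy$ if and only if there is a $q\in P$ such that
$x,y,z$ are $q$-small and
\[q^2-x\mid q^2y-z.\]
This condition is expressible, because Claim~3 applied to $q^2$ provides
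$q^2y$. We have $q^2y-z\equiv xy-z$ modulo $q^2-x$. For $q$-small $x,y,z$ we
also have
\[|xy-z|\leq q^2/16+q/4<q^2-x.\]
So the divisibility holds exactly when $z=xy$.
\qed
\end{proof}

It remains to define $\Div$ and a test. The ring $R$ does not change if we
replace $\lambda$ by $\lambda^2$ or $\lambda^{-2}$, and every
$\lambda^{\pm2}$-system is a $\lambda$-system. So for the rest of this section
we assume $u>v\geq1$. For $k\in\Z$ put
\[U_k=u^{|k|}-v^{|k|}.\]
Then $\lambda^k-1$ is a unit multiple of $U_k$ in $R$. The sequence
$U_0,U_1,U_2,\ldots$ is strictly increasing, $U_k$ is coprime to $uv$ for
$k\neq0$, and the Euclidean algorithm gives
\begin{equation}\label{gcd}
\gcd(U_j,U_k)=U_{\gcd(j,k)}.
\end{equation}
If an integer $N$ is coprime to $uv$, then $R/NR=\Z/N\Z$. It follows that, for
all integers $b$ and $c$,
\begin{equation}\label{divexp}
\lambda^b-1\mid\lambda^c-1\quad\Longleftrightarrow\quad c\in b\Z.
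\end{equation}

\begin{lemma}\label{div}
The relation $\Div$ is definable.
\end{lemma}

\begin{proof}
Take auxiliary variables $x,y$ and the system
\[\lambda^b-1\mid\lambda^c-1,\qquad\lambda^b-1\mid\lambda^y-1,\qquad
\lambda^{5x+2}-1\mid\lambda^{y+1}-1.\]
By \eqref{divexp}, every solution has $c\in b\Z$. If $b=0$, then $y=0$ and
$5x+2$ divides $1$, which is impossible. Conversely, let $(b,c)\in\Div$. By
the Chinese remainder theorem we can choose $x$ with $5x+2$ coprime to $b$,
and then $y\in b\Z$ with $y\equiv-1$ modulo $5x+2$. This solution is proper.
\qed
\end{proof}

The next lemma lets us quantify over residues and multiply them. It rests on
the congruence $(\mu^x-1)/(\mu-1)\equiv x$ modulo $\mu-1$, a familiar tool in
work on Hilbert's tenth problem~\cite{Mat93}.

\begin{lemma}\label{residues}
Let $f$ be a modulus, $g$ an exponential polynomial and $H\in\Z[X]$. The
following relation between the variables of $f$ and $g$ is definable:
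$f\neq0$, and $f\mid gH(x)$ for some $x\in\Z$.
\end{lemma}

\begin{proof}
The condition $f\neq0$ says that finitely many terms are non-zero, so it is
definable by Lemma~\ref{div}. Take new variables $r,s$ with $\Div(r,s)$. Then
$\xi=(\lambda^s-1)/(\lambda^r-1)$ lies in $R$. Let $d$ be the degree of $H$,
and impose the condition
\begin{equation}\label{cleared}
f\cdot(\lambda^r-1)^d\ \bigm|\ g\cdot(\lambda^r-1)^dH(\xi).
\end{equation}
The left side is a modulus with non-zero value. The right side is an
exponential polynomial, as all denominators have been cleared. The condition
is equivalent to $f\mid gH(\xi)$.

The ring $R/fR$ is a finite quotient of $\Z$. So if \eqref{cleared} holds, any
integer $x$ congruent to $\xi$ modulo $f$ satisfies $f\mid gH(x)$. Conversely,
suppose $f\mid gH(x)$, where we may assume $x\geq1$. Choose $r\geq1$ with
$\lambda^r\equiv1\pmod f$ and put $s=rx$. Then
$\xi=1+\lambda^r+\cdots+\lambda^{r(x-1)}\equiv x\pmod f$, and \eqref{cleared}
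holds.
\qed
\end{proof}

We can now prove the main theorem. As usual, $\Phi_d$ denotes the $d$th
cyclotomic polynomial.

\begin{proof}[Theorem~\ref{main}]
By Matiyasevich's theorem~\cite{Mat93}, every recursively enumerable subset of
$\Z^d$ is a projection of the set of integer zeros of an integer polynomial.
In view of Lemmas~\ref{mult} and~\ref{div}, it suffices to find a definable
$(\ell,1)$-test.

Let $\ell$ be a prime divisor of $u$, and let $\kappa$ be the least power of
$\ell$ that does not divide $u$. Then $\kappa$ divides $u^2$. For non-zero
$b,c$, let $\rho(b,c)$ mean that for each $h\in\{1,\ell+1\}$ there is an
integer $x$ with
\begin{equation}\label{rho}
\lambda^{hc}-1\ \bigm|\ (\lambda^{h\kappa b}-1)\,\Phi_\kappa(x).
\end{equation}
This relation is definable by Lemmas~\ref{div} and~\ref{residues}. Put
$d=\gcd(c,\kappa b)$ and $N_h=U_{hc}/U_{hd}$.

\medskip

\noindent
{\em Claim 1.} $\rho(b,c)$ holds if and only if all prime divisors of $N_1$
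and $N_{\ell+1}$ are congruent to $1$ modulo $\kappa$.

\medskip

\noindent
By \eqref{gcd}, condition \eqref{rho} says that $N_h$ divides
$\Phi_\kappa(x)$. The number $N_h$ is coprime to $u$, and so to $\ell$. Modulo
a prime $r\neq\ell$, the roots of $\Phi_\kappa$ are the elements of order
$\kappa$. They are simple, and they exist if and only if
$r\equiv1\pmod\kappa$. The claim follows from Hensel's lemma and the Chinese
remainder theorem.

\medskip

\noindent
{\em Claim 2.} $\rho$ satisfies (T1).

\medskip

\noindent
Let $c=\ell^sb$. If $\ell^s\leq\kappa$, then $d=|c|$ and $N_h=1$. Otherwise
$d=\kappa|b|$. With $\mu=\lambda^{h|b|}$, the number $N_h$ is then a unit
multiple in $R$ of
\[\frac{\mu^{\ell^s}-1}{\mu^\kappa-1}
=1+\mu^\kappa+\mu^{2\kappa}+\cdots+\mu^{\ell^s-\kappa}.\]
Let $r$ be a prime divisor of $N_h$. The order of $\mu$ modulo $r$ divides
$\ell^s$. If it divided $\kappa$, then the displayed sum would be congruent to
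$\ell^s/\kappa$ modulo $r$, which is non-zero because $r\neq\ell$. So the
order is a multiple of $\kappa$, and $r\equiv1\pmod\kappa$.

\medskip

\noindent
{\em Claim 3.} $\rho$ satisfies (T2) with $M=1$.

\medskip

\noindent
Suppose that $\rho(b,c)$ holds and that a prime $p$ divides $c$ but not
$\ell b$. Then $p$ does not divide $d$, so $\gcd(U_{hp},U_{hd})=U_h$. Both
$U_{hp}$ and $U_{hd}$ divide $U_{hc}$, and hence so does their least common
multiple $U_{hp}U_{hd}/U_h$. Thus the positive integer
\[A_h=\frac{U_{hp}}{U_h}=\sum_{i=0}^{p-1}u^{hi}v^{h(p-1-i)}\]
divides $N_h$. By Claim~1 we get $A_1\equiv A_{\ell+1}\equiv1\pmod\kappa$.

On the other hand $u^2\equiv0\pmod\kappa$. Writing $k=\ell+1$, we therefore
have $A_1\equiv v^{p-1}+uv^{p-2}$ and $A_k\equiv v^{k(p-1)}$ modulo $\kappa$.
Hence
\[0\equiv A_1^k-A_k\equiv kuv^{k(p-1)-1}\pmod\kappa.\]
As $kv$ is coprime to $\ell$, it follows that $\kappa$ divides $u$. This
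contradicts the choice of $\kappa$, and the theorem is proved.
\qed
\end{proof}

\section{Abelian-by-cyclic groups}

To handle general abelian-by-cyclic groups we have to allow algebraic values
of $\lambda$. Let $K$ be a number field with ring of integers $\OO_K$, and let
$\lambda\in K^\times\setminus\OO_K^\times$. In this section
$R=\OO_K[\lambda,\lambda^{-1}]$. This is the ring of elements of $K$ that are
integral at every prime where $\lambda$ is a unit. It is a Dedekind domain,
and each of its proper quotients is a finite quotient of $\OO_K$.

We now allow conditions $f\mid g$ in which $f$ and $g$ are arbitrary
exponential polynomials with coefficients in $R$. A relation on $\Z$ is
\emph{$R$-definable} if it is a projection of the solution set of finitely
many such conditions and linear equations. Proper solutions play no role here.

\begin{proposition}\label{algebraic}
Every recursively enumerable subset of $\Z^d$ is $R$-definable.
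\end{proposition}

\begin{proof}
Note that $\lambda$ is not a root of unity. By Schinzel's theorem on primitive
divisors~\cite{Sch74}, for every large enough $j$ there is a prime ideal of
$R$ modulo which $\lambda$ has order exactly $j$. Replacing $\lambda$ by a
positive power does not change $R$. So we may assume that such a prime exists
for every $j\geq1$, and that the conjugates of $\lambda$ generate a
torsion-free multiplicative group. Then \eqref{divexp} holds, and the proof of
Lemma~\ref{div} shows that $\Div$ is $R$-definable.

Lemma~\ref{residues} has the following analogue: if $f$ never vanishes, then
``$f\mid gH(x)$ for some $x\in R$'' is $R$-definable. To see this, take an
integral basis $(\beta_i)$ of $\OO_K$ and variables $r,s_i$ with
$\Div(r,s_i)$, and use \eqref{cleared} with
\[\xi=\sum_i\beta_i\,\frac{\lambda^{s_i}-1}{\lambda^r-1}.\]
This element lies in $R$, and as before it takes every value modulo $f$.

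By Lemma~\ref{mult} it remains to find an $R$-definable test. Put
$N(d)=|R/\Phi_d(\lambda)R|$.

\medskip

\noindent
{\em Claim 1.} There are a prime $\ell$, a power $\kappa$ of $\ell$ and primes
$h_2>h_1>\ell$ with the following properties.
\begin{enumerate}[(a)]
\item Neither $\Phi_{h_1}$ nor $\Phi_{h_2}$ has a root modulo a prime ideal of
$R$ containing $\ell$.
\item For every prime $p>h_2$, the numbers $N(h_1p)$ and $N(h_2p)$ are not
both congruent to $1$ modulo $\kappa$.
\end{enumerate}

\noindent
Let $\pi\in\Z[X]$ be the primitive minimal polynomial of $\lambda$, let
$R_0=\Z[\lambda,\lambda^{-1}]$ and let $\nu=[K:\Q(\lambda)]$. For $d\geq3$ and
a primitive $d$th root of unity $\zeta$ we have
$R_0/\Phi_d(\lambda)R_0\cong\Z[\zeta]/\pi(\zeta)\Z[\zeta]$. The $R_0$-module
$R$ contains a copy of $R_0^\nu$ with finite index. The order of the cokernel
of an injective endomorphism does not change on passing to an invariant
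subgroup of finite index. Hence $N(d)=\prod_\zeta\pi(\zeta)^\nu$, where
$\zeta$ runs through the primitive $d$th roots of unity. (The product is
positive, since these roots come in complex conjugate pairs.)

Choose $\ell$ so that $\lambda$ is a non-unit at some prime of $K$ above
$\ell$. Let $\OO$ be the valuation ring of a finite extension of $\Q_\ell$
containing all conjugates of $K$, and let $\mathbb F$ be its residue field. By
Gauss's lemma, $\pi^\nu$ is a unit $\gamma\in\OO^\times$ times a product of
factors $X-\theta$ and $1-\theta X$, where each $\theta\in\OO$ is a conjugate
of $\lambda$ or $\lambda^{-1}$. Let $\Theta$ be the multiset of these
$\theta$. The submultiset $\Theta_0$ of non-units is non-empty by the choice
of $\ell$. For $d\geq3$ we have
$\prod_\zeta(\zeta-\theta)=\prod_\zeta(1-\theta\zeta)=\Phi_d(\theta)$. So for
distinct primes $h$ and $p$,
\begin{equation}\label{norm}
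N(hp)=\gamma^{(h-1)(p-1)}\prod_{\theta\in\Theta}
\frac{\Phi_h(\theta^p)}{\Phi_h(\theta)}.
\end{equation}

Consider the sequence $k\mapsto\prod_{\theta\in\Theta_0}(1-\theta^k)-1$. It is
a linear combination of geometric progressions whose ratios lie in a
torsion-free group, and its value at $k=0$ is $-1$. By the
Skolem--Mahler--Lech theorem~\cite{Lech53}, a non-zero sequence of this kind
in characteristic zero has only finitely many zeros. So there is a prime
$h_1>|\mathbb F|$ with
\[\omega=\prod_{\theta\in\Theta_0}(1-\theta^{h_1})\neq1.\]
Choose a power $\kappa$ of $\ell$ such that $\omega\neq1$ in the finite ring
$C=\OO/\kappa\OO$, and put $J=|C|\cdot|C^\times|$. The prime divisors of $J$
are at most $|\mathbb F|$, so $h_1$ is coprime to $J$. By Dirichlet's theorem
there is a prime $h_2>\max(h_1,J)$ with $h_2\equiv h_1\pmod J$.

Since $h_i>|\mathbb F|$, the polynomial $\Phi_{h_i}$ has no root in
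$\mathbb F$. This proves (a), and it shows that for $h=h_i$ all numerators and
denominators in \eqref{norm} are units of $\OO$.

For (b) we compute in $C$. Every unit $\theta$ satisfies $\theta^J=1$ and
$1+\theta+\cdots+\theta^{J-1}=0$, so $\Phi_{h_1}(\theta)=\Phi_{h_2}(\theta)$.
Hence $\gamma$ and the units in $\Theta$ contribute the same factors to
\eqref{norm} for $h=h_1$ and $h=h_2$. Every $\theta\in\Theta_0$ satisfies
$\theta^J=0$. It therefore contributes $(1-\theta)/(1-\theta^{h_1})$ for
$h=h_1$, and $1-\theta$ for $h=h_2$. Thus $N(h_2p)=\omega N(h_1p)$ in $C$,
which proves (b).

\medskip

For non-zero $b,c$, let $\rho(b,c)$ mean that for each $h\in\{h_1,h_2\}$ there
is an $x\in R$ with
\begin{equation}\label{rho2}
\Phi_h(\lambda^c)\ \bigm|\ (\lambda^{h\kappa b}-1)\,\Phi_\kappa(x).
\end{equation}
This relation is $R$-definable. Let $M$ be the product of all primes
$p\neq\ell$ such that $p\leq h_2$ or $p$ lies in a prime ideal dividing
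$\lambda^{h_1h_2}-1$.

\medskip

\noindent
{\em Claim 2.} $\rho$ is an $(\ell,M)$-test.

\medskip

\noindent
For (T1), let $c=\ell^sb$ and $\mu=\lambda^{hb}$. By the Chinese remainder
theorem it suffices to solve \eqref{rho2} locally at each prime ideal
$\mathfrak r$ dividing $\Phi_h(\lambda^c)$. By (a) we have
$\ell\notin\mathfrak r$. Since $\Phi_h(\lambda^c)$ divides $\mu^{\ell^s}-1$,
the order of $\mu$ modulo $\mathfrak r$ is a power of $\ell$. If this order is
a multiple of $\kappa$, then $\Phi_\kappa$ has a simple root modulo
$\mathfrak r$, and Hensel's lemma applies. Otherwise $\mu^\kappa\equiv1$, so
$(\mu^{\kappa\ell^s}-1)/(\mu^\kappa-1)\equiv\ell^s$ is a unit at
$\mathfrak r$. Then $\Phi_h(\lambda^c)$ divides $\mu^\kappa-1$ locally, and
any $x$ will do.

For (T2), suppose that $\rho(b,c)$ holds, that $c$ is congruent to $1$ or $2$
modulo $M$, and that a prime $p$ divides $c$ but not $\ell Mb$. Then $p>h_2$.
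By (b), there are $h\in\{h_1,h_2\}$ and a prime ideal $\mathfrak r$ dividing
$\Phi_{hp}(\lambda)$ with $|R/\mathfrak r|\not\equiv1\pmod\kappa$. The odd
prime $h$ divides $M$, so it does not divide $c$. Hence $\Phi_{hp}(\lambda)$
divides $\Phi_h(\lambda^c)$, and $\ell\notin\mathfrak r$ by (a).

It follows that $\Phi_\kappa$ has no root modulo $\mathfrak r$. So
\eqref{rho2} gives $\lambda^{h\kappa b}\equiv1\pmod{\mathfrak r}$. Together
with $\lambda^{hp}\equiv1$ this yields $\lambda^h\equiv1$. Since
$\Phi_{hp}(\lambda)$ divides $\Phi_p(\lambda^h)$, we obtain
$0\equiv\Phi_p(\lambda^h)\equiv p\pmod{\mathfrak r}$. Thus $\mathfrak r$
contains both $p$ and $\lambda^{h_1h_2}-1$. So $p$ divides $M$, a
contradiction.
\qed
\end{proof}

A subset of a group is \emph{Diophantine} if it is the set of values taken by
one variable in the solutions of a finite system of equations.

\begin{theorem}\label{abc}
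Let $G=A\rtimes\langle t\rangle$ be finitely generated, with $A$ abelian and
$t$ of infinite order. If the quotient of $A$ by its torsion subgroup is not a
finitely generated group, then the Diophantine problem for $G$ is undecidable.
In particular, it is undecidable for every finitely generated torsion-free
abelian-by-cyclic group that is not polycyclic.
\end{theorem}

\begin{proof}
We write $A$ additively. It is a finitely generated module over
$\Z[t,t^{-1}]$. Put $V=A\otimes\Q$. If $V$ has infinite dimension, then it has
a non-zero free $\Q[t,t^{-1}]$-summand, and we take $\lambda=2$. Otherwise we
take for $\lambda$ an eigenvalue of $t$ on $V$ that is not an algebraic unit.
Such an eigenvalue exists. If not, the characteristic polynomial of $t$ would
be integral with constant term $\pm1$, and the image of $A$ in $V$ would be a
finitely generated group.

Let $\pi$ be the primitive minimal polynomial of $\lambda$, and put
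$K=\Q(\lambda)$. Then $\overline V=V/\pi(t)V$ is a non-zero $K$-vector space
on which $t$ acts as $\lambda$. We need three Diophantine subsets of $G$.

First, $A$ is the centralizer of any of its elements with non-zero image in
$\overline V$. Second, the kernel $A_0$ of the map $A\to\overline V$ is the
preimage of the torsion subgroup of $A/\pi(t)A$. Since $A$ is Noetherian, this
torsion subgroup has a finite exponent $k$, and so
$A_0=\{y\in A\mid ky\in\pi(t)A\}$ is Diophantine.

Third, choose an integer $\delta\geq1$ with
$\delta R\subseteq\Z[\lambda,\lambda^{-1}]$. Choose integer Laurent
polynomials $c_1,\ldots,c_r$ whose values at $\lambda$ generate $\delta R$ as
an ideal of $\Z[\lambda,\lambda^{-1}]$. The submodule $B=\sum_ic_i(t)A$ is
Diophantine, and its image $\overline B$ in $\overline V$ is a non-zero
finitely generated $R$-module. As $R$ is integrally closed, elements
$f,g\in R$ satisfy $f\mid g$ if and only if
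$g\overline B\subseteq f\overline B$.

Represent an integer variable $x_i$ by a group variable $T_i$ with image $x_i$
in $G/A=\Z$, and define $T_L$ as in Lemma~\ref{translation}. The condition
$L=0$ becomes $T_L\in A$. In a condition $f\mid g$ we multiply both sides by
$\delta$ and absorb powers of $\lambda$ into the terms, so that all
coefficients are integers. Then $f$ and $g$ act on $A$, with $\lambda^L$
acting as conjugation by $T_L$. Let $b_1,\ldots,b_s$ generate the module $B$.
The condition $f\mid g$ holds if and only if there are $Y_1,\ldots,Y_s\in B$
with $gb_i-fY_i\in A_0$ for all $i$. This is a system of equations over $G$,
so the theorem follows from Proposition~\ref{algebraic}.
\qed
\end{proof}

\section{Two-dimensional lamplighter groups and rational constraints}

We now turn to the groups $\Z/n\Z\wr(\Z\times\Z)$ considered in~\cite{LS11}.
Here a test comes from the Frobenius map, as in Denef's work on polynomial
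rings of positive characteristic~\cite{Den79}.

\begin{theorem}\label{lamplighter}
The Diophantine problem for $\Z/n\Z\wr(\Z\times\Z)$ is undecidable for every
$n\geq2$.
\end{theorem}

\begin{proof}
Write the group as $A\rtimes\langle x,y\rangle$ with
$A=(\Z/n\Z)[x^{\pm1},y^{\pm1}]$, and let $a\in A$ be the constant polynomial
$1$. Then $A$ is the centralizer of $a$. Let $\ell$ be a prime divisor of $n$
and put $R=A/\ell A=\mathbb F_\ell[x^{\pm1},y^{\pm1}]$. The value of a group
variable $T$ acts on $A$ by conjugation as a monomial $\overline T$. Let $f,g$
be integer Laurent polynomials in $x$, $y$ and such monomials. Then $f\mid g$
holds in $R$ if and only if $ga=fY+\ell Z$ for some $Y,Z\in A$. So these
conditions can be expressed by equations.

We represent an integer $c$ by two variables $T,T'$ with $\overline T=x^c$ and
$\overline{T'}=y^c$. Such pairs are characterized by
\[x-1\mid\overline T-1,\qquad y-1\mid\overline{T'}-1,\qquad
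x-y\mid\overline T-\overline{T'}.\]
Linear equations are expressed by membership in $A$. Since
$x^b-1\mid x^c-1$ if and only if $c\in b\Z$, the system of Lemma~\ref{div}
expresses $\Div$. Let $\rho(b,c)$ mean that $\Div(b,c)$ holds and
\[1+x^b-y^b\ \bigm|\ 1+x^c-y^c.\]
Write $c=kb$. The ring $R$ is free over
$\mathbb F_\ell[x^{\pm b},y^{\pm b}]$ on a basis containing $1$, so this
divisibility can be tested in the smaller ring. There it says that
$1+X^k=(1+X)^k$ in $\mathbb F_\ell(X)$.

This identity fails for $k\leq0$, as one sees at $X=0$. If $k=\ell^sk'$ with
$k'>1$ coprime to $\ell$, it fails at the coefficient of $X^{\ell^s}$. It
holds for $k=\ell^s$. Thus $\rho$ is an $(\ell,1)$-test, and
Lemma~\ref{mult} reduces Hilbert's tenth problem to the Diophantine problem.
\qed
\end{proof}

With rational constraints a complete classification is possible. The proof
uses the classical observation that $n(n+1)$ is the least common multiple of
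$n$ and $n+1$; compare~\cite{Rob49}.

\begin{theorem}\label{constraints}
A finitely generated metabelian group $G$ has a decidable Diophantine problem
with rational constraints if and only if it is virtually abelian.
\end{theorem}

\begin{proof}
Decidability for finitely generated virtually abelian groups is
known~\cite{CEL23}. Suppose that $G$ is virtually nilpotent but not virtually
abelian. Then it contains a Heisenberg group $\langle x,y\rangle$, with
$z=[x,y]$ central and of infinite order. We argue as in~\cite{DLS15}. Under
the constraints $X\in\langle x\rangle$ and $Y\in\langle y\rangle$, the triple
$([X,y],[x,Y],[X,Y])$ ranges over all triples $(z^i,z^j,z^{ij})$. So Hilbert's
tenth problem can be encoded in $\langle z\rangle$.

Now suppose that $G$ is not virtually nilpotent. The group $A=[G,G]$ is a
finitely generated module over $\Z Q$, where $Q=G/A$. Assume that $Q$ has
finite image in $\Z Q/\mathfrak p$ for each of the finitely many associated
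primes $\mathfrak p$ of $A$. Then a finite index subgroup of $Q$ acts
nilpotently on $A$, and $G$ is virtually nilpotent, a contradiction. So there
are $a\in A$ with prime annihilator $\mathfrak p$, and $t\in G$ whose image
$\lambda$ in $\Z Q/\mathfrak p$ is not a root of unity.

Let $\mathbb F$ be the prime field of the field of fractions of
$\Z Q/\mathfrak p$. After replacing $t$ by a power, we may assume that
$\lambda$ is not a root of any non-zero polynomial in $\mathbb F[X]$ with
coefficients in $\{0,\pm1,\pm2\}$. This is clear if $\lambda$ is
transcendental over $\mathbb F$. Otherwise $\mathbb F=\Q$, and by Kronecker's
theorem some absolute value has $|\lambda|>1$. Once $|\lambda|>3$, the leading
term of such a polynomial dominates.

For a word $w=w_0\cdots w_{k-1}$ over $\{0,1\}$ put $f_w=\sum_iw_iX^i$. The
homomorphism $0\mapsto t$, $1\mapsto at$ sends $w$ to $(f_w(t)a)\,t^k$. Given
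$t^m$ and a regular language $L$, require a variable $Y$ to commute with $a$
and require $Yt^{2m}$ to lie in the image of $L$. No non-trivial power of $t$
commutes with $a$. So this says exactly that $Y=f_w(t)a$ for some $w\in L$ of
length $2m$.

Represent positive integers $n,m$ by elements $t^n,t^m$ of the rational set
$\{t\}^+$. Constrain $Y_1,Y_2,Y_3$ as above, using the languages
\[\{00,10\}^*,\qquad\{00,01\}^*,\qquad 11\{00,01,10\}^*,\]
and let $f_1,f_2,f_3$ be the corresponding polynomials. Impose the equations
\[(t^{2n}-1)Y_1=(t^{2m}-1)a,\qquad(t^{2n+2}-1)Y_2=t(t^{2m}-1)a,\qquad
Y_3=Y_1+Y_2,\]
written additively. By the choice of $t$, they are equivalent to the same
identities between polynomials over $\mathbb F$. The first two say that $n$
and $n+1$ divide $m$, and that
\[f_1=\sum_{0\leq j<m,\ n\mid j}X^{2j},\qquad
f_2=\sum_{0\leq j<m,\ n+1\mid j}X^{2j+1}.\]
The third can then be satisfied if and only if no $j$ with $0<j<m$ is
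divisible by both $n$ and $n+1$. So the system is solvable exactly when
$m=\sigma(n)$, where $\sigma(n)=n(n+1)$. Since
$\sigma(i+j)=\sigma(i)+\sigma(j)+2ij$, this expresses multiplication of
positive integers, and Hilbert's tenth problem again gives undecidability.
\qed
\end{proof}

\end{document}
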